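\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{THE END OF THE STABLE RANGE FOR MAPPING CLASS GROUPS AND BRAID CLASSES BEYOND IT}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We show that the known range for integral homology stability of mapping class groups is optimal in every odd degree. In genus $3k-1$ the homology in degree $2k-1$ is an extension of the stable homology by a non-trivial cyclic group, and we compute its order. In genus $3k$ and degree $2k$ the corresponding kernel is cyclic of order dividing $\gcd(k+1,10)$. We also prove that, for every prime $p$, the geometric embedding of the braid group is non-trivial in mod $p$ homology in infinitely many genera.
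\end{abstract}

\section{Introduction}

Write $\Gamma_{g,n}$ for the mapping class group of a compact oriented surface of genus $g$ whose $n$ boundary circles are kept fixed. Adding handles gives inclusions $\Gamma_{g,1}\subset\Gamma_{g+1,1}$ with union $\Gamma_\infty$, and hence maps
\begin{equation}\label{stab}
H_d(\Gamma_{g,1})\longrightarrow H_d(\Gamma_\infty).
\end{equation}
Coefficients are integral unless others are shown. The target is described by the Madsen--Weiss theorem [MW]. Harer's theorem [H], as improved in [Iv], [Bo] and [RW1], says that \eqref{stab} is an isomorphism for $3d\le 2g-2$. Galatius, Kupers and Randal-Williams [GKRW] showed that it is onto for $3d\le 2g+1$. By a relation of Morita [Mo] it is not onto when $(g,d)=(3k-1,2k)$.

So the slope $2/3$ is correct, and the first undecided cases form the two families
$$
(g,d)=(3k-1,\,2k-1)\qquad\text{and}\qquad (g,d)=(3k,\,2k).
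$$
Here \eqref{stab} is onto and is a rational isomorphism [GKRW]. For $k=1$ its kernels are $\bZ/10$ and $\bZ/2$, the latter by Sakasai [Sa]. As far as we know, neither kernel has been determined for any other $k$; compare [HVW] and [BBK].

\medskip

Our first goal is to find these kernels. Let $b(k)$ be the number of ones in the binary expansion of $k$, and let $\bar k\in\{0,1,2,3\}$ be the remainder of $k$ modulo $4$. In section 3 we prove that for every $k\ge1$ there is an exact sequence
\begin{equation}\label{main}
0\longrightarrow \bZ/N_k\longrightarrow H_{2k-1}(\Gamma_{3k-1,1})\longrightarrow H_{2k-1}(\Gamma_\infty)\longrightarrow 0,
\qquad
N_k=2^{\,b(k)}\cdot 5^{\,\lfloor k/4\rfloor+b(\bar k)}.
\end{equation}
The first values of $N_k$ are $10,10,100,10,100,100,1000,50$. In particular {\em the stable range cannot be improved in any odd degree}. The proof combines the secondary stability theorem of [GKRW], recalled in section 2, with the arithmetic of the first Faber--Zagier relation.

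In section 4 we show that the kernel in the second family is cyclic of order dividing $\gcd(k+1,10)$. So in degrees $d\equiv 0,4,12,16 \bmod 20$ stability begins one genus earlier than was known, and this is optimal. In the other even degrees $d>2$ the exact genus remains undecided between two consecutive values.

\medskip

Our second goal concerns the geometric embedding $\phi:B_{2g+2}\to\Gamma_{g,2}$, which takes the standard generators of the braid group to Dehn twists along a chain of curves. As conjectured by Harer, it is zero on reduced homology in the stable range [SoT], [SeT]. B\"odigheimer and Tillmann [BT] asked whether for $g\ge 3$ it is zero on all reduced $\bF_p$-homology. In genus $2$ a class of order $3$ coming from $B_6$ is known [BBK]. In section 5 we answer the question negatively for every prime: when $g+1$ is a power of $p$, the top class in $H_{2g+1}(B_{2g+2};\bF_p)$ and its integral Bockstein both survive. That section is independent of the others.

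\section{Relative homology}

Put $H_{g,d}=H_d(\Gamma_{g,1})$ and $Q_{g,d}=H_d(\Gamma_{g,1},\Gamma_{g-1,1})$, with $Q_{0,d}=H_{0,d}$. Boundary connected sum makes $H=\bigoplus H_{g,d}$ a ring, graded commutative in $d$, and $Q=\bigoplus Q_{g,d}$ an $H$-module. Stabilisation is multiplication by the class $\sigma\in H_{1,0}$ of a point. Thus there is an exact sequence of maps, $H$-linear up to sign,
\begin{equation}\label{les}
H_{g-1,d}\xrightarrow{\ \sigma\ }H_{g,d}\xrightarrow{\ q\ }Q_{g,d}\xrightarrow{\ \partial\ }H_{g-1,d-1}\xrightarrow{\ \sigma\ }H_{g,d-1}.
\end{equation}

Let $\kappa_m\in H^{2m}(\Gamma_\infty)$ be the Miller--Morita--Mumford classes, with the signs used in algebraic geometry. Let $D\in H_{1,1}$ be the class of a non-separating Dehn twist. The following groups are known; see [GKRW, \S3] and [BBK, \S1].
\begin{equation}\label{low}
\begin{gathered}
H_{1,1}=\bZ\cdot D,\qquad H_{2,1}=\bZ/10\cdot\sigma D,\qquad H_{g,1}=0\ \text{ for } g\ge3,\\
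H_{3,2}=\bZ\cdot w\ \oplus\ \bZ/2\cdot\sigma D^2,\qquad H_{4,2}=\bZ\cdot\sigma w,\qquad \kappa_1(w)=12.
\end{gathered}
\end{equation}

\begin{theorem}[{[GKRW, Theorems A and B]}]\label{gkrw}
We have $Q_{g,d}=0$ for $3d<2g$, and $Q_{3k,2k}\cong\bZ$. There is an $H$-linear map $\Phi:Q\to Q$ of bidegree $(3,2)$ which maps onto $Q_{g,d}$ whenever $4d\le 3g-1$.
\end{theorem}

The map $\Phi$ is constructed in [GKRW, \S5] as a map of modules on the chain level, which is why it is $H$-linear. The class $\Phi(1)$ generates $Q_{3,2}$, so \eqref{les} and \eqref{low} give $q(w)=\pm10\,\Phi(1)$. We choose the sign of $\Phi$ to make this a plus, and set
$$
\mu_k=\Phi^k(1)\in Q_{3k,2k},\qquad \tau_k=\partial\mu_k\in H_{3k-1,2k-1}.
$$
By Theorem \ref{gkrw} the class $\mu_k$ is a generator, and by linearity
\begin{equation}\label{wk}
q(w^k)=10^k\mu_k.
\end{equation}
The groups $H_{3k,2k-1}$ and $H_{3k+1,2k}$ are stable. Hence the kernel of \eqref{stab} in the first family is generated by $\tau_k$, and in the second family it is $\partial Q_{3k+1,2k+1}$.

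\section{The kernel in odd degrees}

\begin{theorem}\label{odd}
For every $k\ge1$ the kernel of $H_{2k-1}(\Gamma_{3k-1,1})\to H_{2k-1}(\Gamma_\infty)$ is cyclic of order $N_k=2^{b(k)}\,5^{\lfloor k/4\rfloor+b(\bar k)}$.
\end{theorem}

We first identify the order of $\tau_k$ with the divisibility of a stable characteristic class, and then compute that divisibility.

\subsection{A divisibility problem.}

Define rational numbers $\alpha_j$ and $a_m$ by
$$
a(t)=\sum_{j\ge0}\alpha_jt^j=\sum_{j\ge0}\frac{(6j)!}{(2j)!\,(3j)!}\Big(\frac t{72}\Big)^j,
\qquad \log a(t)=\sum_{m\ge1}a_mt^m,
$$
so that $a_1=5/6$. Let $\rho_k\in H^{2k}(\Gamma_\infty;\bQ)$ be the component of degree $2k$ of
$$
\rho=\exp\Big(-\sum_{m\ge1}a_m\kappa_m\Big).
$$
The Faber--Zagier relation for the empty partition, proved in [Io] and [PP], says that $\rho_k$ vanishes on the moduli space of curves of genus $g$ if $g\le 3k$ and $g\equiv k+1 \bmod 2$. We need only the consequence
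\begin{equation}\label{fz}
\rho_k=0\quad\text{in } H^{2k}(\Gamma_{3k-1,1};\bQ).
\end{equation}
The $\kappa_m$ are additive under boundary connected sum. Therefore $\rho_{k+l}(xy)=\rho_k(x)\rho_l(y)$ for homology classes $x$ and $y$ of degrees $2k$ and $2l$.

\begin{lemma}\label{order}
Let $n_k$ be the order of $\tau_k$. Then $\rho_k\big(H_{2k}(\Gamma_\infty)\big)=n_k\bZ$. Moreover $n_k$ divides $10^k$, and $n_{k+l}$ divides $n_kn_l$.
\end{lemma}

\begin{proof}
By \eqref{les} the image of $q:H_{3k,2k}\to Q_{3k,2k}$ is generated by $n_k\mu_k$. It contains $10^k\mu_k$ by \eqref{wk}. By \eqref{fz} the homomorphism $\rho_k:H_{3k,2k}\to\bQ$ vanishes on the kernel of $q$, so it factors through this infinite cyclic image. Now $\rho_1(w)=-10$, and so $\rho_k(w^k)=(-10)^k$. Comparing with \eqref{wk}, the induced homomorphism sends $n_k\mu_k$ to $(-1)^kn_k$. As $H_{3k,2k}$ maps onto $H_{2k}(\Gamma_\infty)$, the first claim follows. The last one follows from the multiplicativity of $\rho$.
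\end{proof}

The rational form of this argument is known; see [Bo] and [GKRW]. We show that $n_k=N_k$, for which only the primes $2$ and $5$ need attention.

\subsection{The coefficients $a_m$.}

Put $F(t)=a(t)\,a(-t)$. The next identities are classical, being the formal versions of the product and the Wronskian of the two Airy functions.

\begin{lemma}\label{airy}
We have
$$
F=\sum_{j\ge0}\frac{(6j-1)!!}{3^j}\,\frac{(2t^2)^j}{j!}=1+10\,t^2+2310\,t^4+\cdots,
\qquad
\frac1F=1-12\sum_{m\ \mathrm{odd}}m\,a_m\,t^{m+1}.
$$
\end{lemma}

\begin{proof}
Let $\theta=t\,d/dt$ and $u=\theta a/a=\sum m\,a_mt^m$. The recursion $6(j+1)\alpha_{j+1}=(6j+1)(6j+5)\alpha_j$ translates into
$$
u=t\big(6\theta u+6u^2+6u+\tfrac56\big).
$$
Let $u_+$ and $u_-$ be the even and odd parts of $u$, so that $2u_+=\theta F/F$. The even part of the equation is $u_+(1-12tu_-)=6\theta(tu_-)$. This integrates to $1/F=1-12tu_-$, which is the second identity. Substituting for $u_\pm$ in the odd part gives
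$$
F^2-1=t^2\big(72F\theta^2F-36(\theta F)^2+72F\theta F+20F^2\big).
$$
Apply $\theta$ and divide by $2F$ to obtain $\theta F=4t^2(\theta+1)(3\theta+1)(3\theta+5)F$. This recursion gives the first identity.
\end{proof}

We write $v_p$ for the $p$-adic valuation, and use $v_2(2^j/j!)=b(j)$.

\begin{lemma}\label{val}
\begin{enumerate}
\item[(i)] For $m$ even $v_2(a_m)\ge b(m)-1$, and for $m$ odd $v_2(a_m)\ge b(m+1)-2$.
\item[(ii)] If $4\nmid m$ then $v_5(a_m)\ge\lceil m/4\rceil$.
\item[(iii)] The coefficients of $f(t)=\exp\big(-\sum_{4\mid m}a_mt^m\big)=\sum f_jt^j$ satisfy $v_5(f_j)\ge j/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The series $\sum c_jz^j/j!$ with $c_j\in\bZ_{(2)}$ form a ring. It is closed under differentiation and integration, and its elements with constant term $1$ are units. With $z=2t^2$ it contains $F$, and hence also $1/F$ and $\log F=2\sum_{m\text{ even}}a_mt^m$. So the coefficient of $t^{2j}$ in each of these has valuation at least $b(j)=b(2j)$. Now use Lemma \ref{airy}.

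For (ii) and (iii) we first show that $v_5(\alpha_j)\ge j/4$. Let $s$ be the sum of the digits of $j$ in base $5$, so that $v_5(j!)=(j-s)/4$. By Legendre's formula
$$
v_5(\alpha_j/j!)=\sum_{i\ge1}\Delta(j/5^i),\qquad \Delta(x)=\lfloor6x\rfloor-\lfloor3x\rfloor-\lfloor2x\rfloor-\lfloor x\rfloor.
$$
The function $\Delta$ has period $1$, is non-negative, and is at least $1$ on $[\frac16,1)$. Each non-zero digit of $j$ gives an index $i$ for which $j/5^i$ has fractional part at least $\frac15$. So the sum is at least $s/4$, as required.

Let $\varpi=5^{1/4}$ and $\cO=\bZ_5[\varpi]$. We have shown that $a(t/\varpi)\in\cO[[t]]$. Since the $\alpha_j$ are rational, its coefficients in degrees not divisible by $4$ lie in $\varpi\cO$. Hence
$$
a(t/\varpi)=c(t^4)\,\big(1+\varpi h(t)\big)\qquad\text{with } c-1,\ h\in t\,\cO[[t]].
$$
As $\varpi^n/n\in\varpi\cO$ for all $n\ge1$, the logarithm of the second factor lies in $\varpi\cO[[t]]$. So $v_5(a_m)>m/4$ when $4\nmid m$, which is (ii). Finally $f(t)=\prod_{\zeta^4=1}a(\zeta t)^{-1/4}$, and both $\zeta$ and $-1/4$ lie in $\bZ_5$. So $f(t/\varpi)\in\cO[[t]]$, which is (iii).
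\end{proof}

\subsection{The order of $\tau_k$.}

For a homogeneous class $x\in H^*(\Gamma_\infty;\bQ)$ let $v_p(x)$ be the least valuation of its values on integral homology classes. Thus $v_p(x)\ge e$ exactly when $p^{-e}x$ comes from $\bZ_{(p)}$-cohomology. In particular $v_p(xy)\ge v_p(x)+v_p(y)$.

Modulo torsion, $\kappa_m$ is divisible by $2$ if $m$ is even, and by the denominator of $B_{m+1}/(m+1)$ if $m$ is odd, where $B_{m+1}$ is the Bernoulli number [GMT, Theorem A]. By von Staudt's theorem this gives, for all $m\ge 1$,
\begin{equation}\label{gmt}
v_2(\kappa_m)\ge 1+v_2(m+1),\qquad\text{and}\qquad v_5(\kappa_m)\ge1\ \text{ if } \bar m=3.
\end{equation}

\begin{proof}[Proof of Theorem \ref{odd}]
Put $\omega_2(k)=b(k)$ and $\omega_5(k)=\lfloor k/4\rfloor+b(\bar k)$. Then $\omega_5(k)=k/4+\epsilon(k)$, where $\epsilon(k)=0,\frac34,\frac12,\frac54$ for $\bar k=0,1,2,3$. Both functions $\omega_p$ are subadditive. By Lemma \ref{order} we must show that $v_p(n_k)=v_p(\rho_k)$ equals $\omega_p(k)$ for $p=2,5$.

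\smallskip
{\it Upper bounds.}
Consider the bundle of projective lines $\mathbb P(\cO(1)\oplus\cO)$ over $\bC P^{2j}$. If $x$ generates the second cohomology of the base, this bundle has $\kappa_m=-2x^m$ for $m$ even and $\kappa_m=0$ for $m$ odd. So its class $\rho$ is $F(x)$. The bundle defines a map from $\bC P^{2j}$ to the infinite loop space $\Omega^\infty MTSO(2)$. Each component of that space has the integral homology of $\Gamma_\infty$, compatibly with the $\kappa_m$ [MW]. Hence $n_{2j}$ divides the coefficient of $t^{2j}$ in $F$.

By Lemma \ref{airy} we get $v_2(n_{2j})\le b(j)$, $v_5(n_2)\le1$ and $v_5(n_4)\le1$. Together with $n_1\mid 10$ and $n_{k+l}\mid n_kn_l$, this gives $v_p(n_k)\le\omega_p(k)$ for both primes.

\smallskip
{\it Lower bounds.}
Call a class $1+x_1+x_2+\cdots$, with $x_k$ of degree $2k$, {\it $p$-admissible} if $v_p(x_k)\ge\omega_p(k)$ for all $k$. By subadditivity, products of $p$-admissible classes are $p$-admissible. We factor $\rho$ into such classes.

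Let $p=2$. Since $b(m)=b(m+1)-1+v_2(m+1)$, Lemma \ref{val}(i) and \eqref{gmt} give $v_2(a_m\kappa_m)\ge b(m)$ for all $m$. Therefore
$$
v_2\big((a_m\kappa_m)^n/n!\big)\ \ge\ n\,b(m)-n+b(n)\ \ge\ b(n)\,b(m)\ \ge\ b(nm).
$$
So every factor $\exp(-a_m\kappa_m)$ is $2$-admissible.

Let $p=5$ and $4\nmid m$. Lemma \ref{val}(ii) and \eqref{gmt} give $v_5(a_m\kappa_m)\ge\omega_5(m)$. Therefore
$$
v_5\big((a_m\kappa_m)^n/n!\big)\ \ge\ \frac{nm}4+n\,\epsilon(m)-\frac{n-1}4 .
$$
The left side is an integer, so it is at least $\lceil nm/4\rceil$. This equals $\omega_5(nm)$ unless $nm\equiv3\bmod4$. In that case $m$ is odd and $\epsilon(m)\ge\frac34$, so for $n\ge2$ the right side is at least $nm/4+5/4=\omega_5(nm)$. The case $n=1$ is already known. Hence $\exp(-a_m\kappa_m)$ is $5$-admissible.

It remains to treat $\exp(-\sum_{4\mid m}a_m\kappa_m)$. Work in large genus, and let $\xi$ be the bundle of holomorphic quadratic differentials minus the bundle of holomorphic $1$-forms. By the Grothendieck--Riemann--Roch theorem [Mu] we have $m!\,\mathrm{ch}_m(\xi)=\kappa_m$ for $m\ge1$. So the class in question is the multiplicative characteristic class of $\xi$ with characteristic series $f$. Its component of degree $2k$ is
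$$
\sum_{\lambda} f_{\lambda_1}f_{\lambda_2}\cdots\ m_\lambda(\xi),
$$
where $\lambda$ runs over the partitions of $k$. The monomial symmetric functions $m_\lambda(\xi)$ are integral polynomials in the Chern classes. The sum vanishes unless $4\mid k$, and then by Lemma \ref{val}(iii) it has valuation at least $k/4=\omega_5(k)$.
\end{proof}

\noindent{\bf Remark.}
For example $\rho_2=\frac{25}{72}\kappa_1^2-5\kappa_2$ is divisible by exactly $10$. Since $H_3(\Gamma_\infty)\cong\bZ/12$ by [E], the group $H_3(\Gamma_{5,1})$ has order $120$.

\section{The kernel in even degrees}

\begin{theorem}\label{even}
For every $k\ge1$ the kernel of $H_{2k}(\Gamma_{3k,1})\to H_{2k}(\Gamma_\infty)$ is generated by $D\tau_k$, and its order divides $\gcd(k+1,10)$.
\end{theorem}

The number $k+1$ will come from a Leibniz rule for $\mu_{k+1}$.

\subsection{Products of relative classes.}

The chains on $\coprod_{g\ge0}B\Gamma_{g,1}$ form an $E_2$-algebra, graded by genus. Its graded modules therefore form a monoidal stable category, with tensor product exact in each variable and with unit $\one$ the algebra itself [Lu, \S5.1.4]. We treat quotients of $\one$ as one treats Moore spectra; compare [RW2].

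Write $N[g,d]$ for a module $N$ shifted by $(g,d)$. Maps $\one[g,d]\to N$ correspond to elements of $H_{g,d}(N)$. For $j=1,2$ define $M_j$ by the cofibre sequence
$$
\one[j,0]\xrightarrow{\ \sigma^j\ }\one\xrightarrow{\ q_j\ }M_j\xrightarrow{\ \partial_j\ }\one[j,1].
$$
Then $H_{g,d}(M_j)=H_d(\Gamma_{g,1},\Gamma_{g-j,1})$, and $j=1$ gives \eqref{les}. There is a map $\pi:M_2\to M_1$ with $\pi q_2=q_1$ and $\partial_1\pi=\sigma\partial_2$. Put $\delta=q_1\partial_2:M_2\to M_1[2,1]$.

\begin{lemma}\label{prod}
There are products $m_j:M_j\otimes M_j\to M_j$ which restrict to the identity on $M_j\otimes\one$ and on $\one\otimes M_j$. For homology classes $x,y$ of $M_2$ of even degree they satisfy
$$
\pi(x\cdot y)=\pi x\cdot\pi y,\qquad \delta(x\cdot y)=\delta x\cdot\pi y+\pi x\cdot\delta y.
$$
\end{lemma}

\begin{proof}
The module $M_j\otimes M_j$ is obtained from the union of its two axes, $M_j\cup_\one M_j$, by attaching one cell of bidegree $(2j,2)$. The obstruction to extending the fold map lies in $H_{2j,1}(M_j)=H_1(\Gamma_{2j,1},\Gamma_{j,1})$. This group is zero by Theorem \ref{gkrw}.

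The same cell structure shows that two maps $M_2\otimes M_2\to N$ which agree on each axis are homotopic, provided that $H_{0,1}(N)=H_{4,2}(N)=0$. This holds for $N=M_1$ and for $N=M_1[2,1]$, because $Q_{4,2}=Q_{2,1}=0$. Now $\pi m_2$ and $m_1(\pi\otimes\pi)$ both restrict to $\pi$ on each axis. As $\delta q_2=0$, the maps $\delta m_2$ and $m_1(\delta\otimes\pi)+m_1(\pi\otimes\delta)$ both restrict to $\delta$ on each axis.
\end{proof}

The resulting product on $Q$ is $H$-bilinear with the usual signs, and $q(x)\cdot y=xy$. So \eqref{wk} implies
$$
\mu_k\cdot\mu_l=\mu_{k+l},
$$
because the two sides have the same non-zero multiple in a torsion free group.

\begin{lemma}\label{leibniz}
There are an integer $u$ prime to $10$ and classes $y_k\in H_{3k-2,2k-1}$, for $k\ge1$, with
$$
\sigma y_k=\tau_k\qquad\text{and}\qquad q(y_k)=k\,u\,D\mu_{k-1}.
$$
\end{lemma}

\begin{proof}
Since $Q_{2,1}=0$, the class $\mu_1$ lifts along $\pi$ to a class $\nu_1\in H_{3,2}(M_2)$. Write $\partial_2\nu_1=uD$. Then $u\sigma D=\tau_1$ generates $H_{2,1}$, so $u$ is prime to $10$. Put $\nu_{k+1}=\nu_k\cdot\nu_1$ and $y_k=\partial_2\nu_k$. By Lemma \ref{prod} we have $\pi\nu_k=\mu_k$, and so $\sigma y_k=\tau_k$. By induction
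$$
q(y_{k+1})=\delta\nu_k\cdot\mu_1+\mu_k\cdot q(uD)=k\,uD\mu_k+uD\mu_k. \qedhere
$$
\end{proof}

\subsection{Stable classes in genus three.}

\begin{lemma}\label{three}
The map $H_3(\Gamma_{3,1})\to H_3(\Gamma_\infty)\cong\bZ/12$ is onto.
\end{lemma}

\begin{proof}
Let $\zeta$ be a primitive twelfth root of unity. The curve $y^2=x^7-x$ has genus $3$, and its automorphism $(x,y)\mapsto(\zeta^2x,\zeta y)$ fixes the point $(0,0)$. This gives a subgroup $\bZ/12$ of the mapping class group $\Gamma_3^1$ with one marked point. The generator acts on holomorphic $1$-forms with eigenvalues $\zeta,\zeta^3,\zeta^5$. So the representation of $\bZ/12$ on the complex first cohomology of the curve has $c_2=-35c^2=c^2$, where $c$ generates $H^2(\bZ/12)$.

The class $c_2$ of the standard representation of $Sp_\infty(\bZ)$ is rationally trivial, since the bundle is flat. It is therefore the Bockstein of a class in $H^3(Sp_\infty(\bZ);\bQ/\bZ)$, which restricts to a generator on $\bZ/12$. Hence the image of $H_3(\Gamma_3^1)$ in $H_3(Sp_\infty(\bZ))$ contains an element of order $12$.

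The Gysin sequence $H_3(\Gamma_{3,1})\to H_3(\Gamma_3^1)\to H_1(\Gamma_3^1)=0$ shows that the same holds for the image of $H_3(\Gamma_{3,1})$. The map from this group factors through $H_3(\Gamma_\infty)$, which is $\bZ/12$ by [E].
\end{proof}

\subsection{The order of the kernel.}

\begin{proof}[Proof of Theorem \ref{even}]
By Lemma \ref{leibniz} we have
$$
10\,D\tau_k=(10\,\sigma D)\,y_k=0\qquad\text{and}\qquad (k+1)\,u\,D\tau_k=\pm\,\partial q(y_{k+1})=0.
$$
So the order of $D\tau_k$ divides $\gcd(k+1,10)$. It remains to show that $D\tau_k=\pm\partial(D\mu_k)$ generates $\partial Q_{3k+1,2k+1}$.

For $k=1$ this follows from \eqref{low}, as $D\tau_1=\sigma D^2$. Thus $Q_{4,3}$ is generated by $D\mu_1$ and $q(H_{4,3})$. For $k\ge2$, Theorem \ref{gkrw} gives $Q_{3k+1,2k+1}=\Phi^{k-1}Q_{4,3}$. This group is therefore generated by $D\mu_k$ and the classes $x\mu_{k-1}$ with $x\in H_{4,3}$. We must show that each $x\tau_{k-1}$ is a multiple of $D\tau_k$.

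The kernel of $H_{5,3}\to H_3(\Gamma_\infty)$ is generated by $\tau_2=\sigma y_2$. So by Lemma \ref{three} we can write $\sigma x=\sigma^2x'+n\,\sigma y_2$ with $x'\in H_{3,3}$ and $n\in\bZ$. Since $\sigma^2y_{k-1}=\sigma\tau_{k-1}=0$, we find
$$
x\tau_{k-1}=(\sigma x)\,y_{k-1}=n\,y_2\tau_{k-1}=\pm n\,\partial\big(q(y_2)\cdot\mu_{k-1}\big)=\pm2nu\,\partial(D\mu_k). \qedhere
$$
\end{proof}

\begin{corollary}\label{range}
For $d\ge1$ let $g(d)$ be the least genus from which on \eqref{stab} is an isomorphism. Then
$$
g(d)=\frac{3d+3}2\quad\text{for all odd } d,\qquad\quad g(d)=\frac{3d}2\quad\text{for } d\equiv0,4,12,16 \bmod 20 .
$$
With coefficients in $\bZ[\frac1{10}]$ the map \eqref{stab} is an isomorphism whenever $3d\le2g$.
\end{corollary}

\begin{proof}
The map is an isomorphism for $3d\le2g-2$. It is not onto for $(g,d)=(3k-1,2k)$, by \eqref{fz} and because $\rho_k\ne0$ stably. Now apply Theorems \ref{odd} and \ref{even}.
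\end{proof}

\noindent{\bf Remark.}
In the range $3d\le2g$ the group $H_d(\Gamma_{g,n})$ does not depend on $n\ge0$; see [W, Theorems 1.1 and 1.2]. So Theorems \ref{odd} and \ref{even} also hold for closed surfaces and for any number of boundary circles.

In the even degrees not covered by the corollary, $g(2k)$ equals $3k+1$ if $D\tau_k\ne0$, and $3k$ otherwise. We have not decided which occurs for $k>1$.

\section{The geometric embedding in unstable homology}

Let $r=g+1\ge2$. We recall from [CLM, p.~347] that $H_{2r-1}(B_{2r};\bF_p)$ is one-dimensional if $r=p^i$, and is zero otherwise. Its generator is the class called $y_i$ in [BT, \S6], or $x_{i+1}$ if $p=2$, and it has non-zero Bockstein. The group $B_{2r}$ has cohomological dimension $2r-1$ and no rational homology above degree $1$. It follows that $H_{2r-2}(B_{2r})$ is $\bZ/p$ if $r$ is a power of a prime $p$, and is zero if $r$ is not a prime power.

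\begin{theorem}\label{braid}
Let $p$ be any prime and $g=p^i-1$ with $i\ge1$. Then $\phi$ induces injections
$$
\bF_p\cong H_{2g+1}(B_{2g+2};\bF_p)\longrightarrow H_{2g+1}(\Gamma_{g,2};\bF_p)
\quad\text{and}\quad
\bZ/p\cong H_{2g}(B_{2g+2})\longrightarrow H_{2g}(\Gamma_{g,2}).
$$
\end{theorem}

We detect these classes through affine actions of $\Gamma_{g,2}$. Affine groups were used for a similar purpose by Lahtinen [La], for holomorphs of free groups at the prime $2$.

\subsection{Classes of affine actions.}

Let a group $G$ act affinely on a real affine space $E$ of dimension $n$. Suppose that it preserves a subset $\Lambda$ which is an orbit of a lattice of translations. Take coefficients twisted by the orientation of $E$. The cohomology of $(E,E\smallsetminus\Lambda)$ is concentrated in degree $n$. So there is a unique class $U\in H^n_G(E,E\smallsetminus\Lambda)$ which restricts to the orientation class at each point of $\Lambda$. After the Borel construction, $U$ is the Thom class of the normal bundle of $\Lambda$. Let
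$$
z(E,\Lambda)\in H^n_G(E)=H^n(G)
$$
be its image. This class is natural in $G$. If $G$ is the lattice of translations itself, it is dual to a point in the torus $E/G$, and so is a generator.

Now let $\Sigma$ be the surface of genus $g$ with two boundary circles, and choose a point $P_\pm$ on each of them. There is an exact sequence of $\Gamma_{g,2}$-modules
$$
0\longrightarrow V\longrightarrow L\xrightarrow{\ \varepsilon\ }\bZ\longrightarrow0,
\qquad V=H_1(\Sigma),\quad L=H_1(\Sigma,\{P_+,P_-\}).
$$
The rank of $V$ is $n=2r-1$. Dehn twists generate $\Gamma_{g,2}$ and act on $V$ with determinant $1$, so the coefficients are untwisted. For $m\in\bZ$ let $E_m\subset L\otimes\bR$ be the hyperplane $\varepsilon=m$, and put
$$
z_m=z(E_m,E_m\cap L)\in H^{2r-1}(\Gamma_{g,2}).
$$

\begin{lemma}\label{torsion}
The class $z_r-r^nz_1$ has finite order.
\end{lemma}

\begin{proof}
We use Sullivan's argument [Su]; see also [BCG]. The Borel construction on $E_1/V$ is a torus bundle $T$ over $B\Gamma_{g,2}$, with a zero section $o$ given by $E_1\cap L$. Let $[o]\in H^n(T)$ be its dual class, and let $[r]:T\to T$ be fibrewise multiplication by $r$. Division by $r$ identifies $E_r$ with $E_1$, and it identifies $E_r\cap L$ with the preimage of the $r$-torsion points. So $z_1$ and $z_r$ are the pullbacks of $[o]$ and $[r]^*[o]$ along the same map $(E_1)_{h\Gamma_{g,2}}\to T$.

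By the Serre spectral sequence, $[r]^*$ is diagonalisable on $H^n(T;\bQ)$, with eigenvalues among $1,r,\dots,r^n$. The transfer satisfies $[r]_*[r]^*=r^n$ and $[r]_*[o]=[o]$. Hence $[r]^*[o]=r^n[o]$ rationally.
\end{proof}

\subsection{Restriction to doubled braids.}

\begin{lemma}\label{cable}
If $r$ is a power of $p$, then $\phi^*z_r$ is non-zero modulo $p$.
\end{lemma}

\begin{proof}
View $\Sigma$ as the double cover of a disk branched in $2r$ points, so that $\phi$ is given by lifting. Enclose the branch points in pairs in $r$ disjoint small disks. Braiding these disks, and performing half twists inside them, defines a homomorphism $G=\bZ^r\rtimes B_r\to B_{2r}$. It suffices to show that $z_r$ is non-zero modulo $p$ on $G$.

The small disks lift to $r$ annuli. Their complement in $\Sigma$ has two planar components $\Sigma_\pm\ni P_\pm$, each preserved by $G$. Let $c_1,\dots,c_r$ be the cores of the annuli, oriented as boundary curves of $\Sigma_+$. The sequence of the triple $(\Sigma,\ \Sigma_+\sqcup\Sigma_-,\ \{P_+,P_-\})$ gives
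$$
0\longrightarrow A\longrightarrow L\xrightarrow{\ h\ }\bZ^r\longrightarrow0.
$$
Here $A$ has basis $c_1,\dots,c_r$, the coordinate $h_j$ counts crossings of the $j$-th annulus, and $\varepsilon=\sum h_j$. On both $A$ and $\bZ^r$ the group $G$ acts by permutations, through $B_r$. The $j$-th generator of $\bZ^r\subset G$ is the Dehn twist about $c_j$, and acts on $L$ by $x\mapsto x\pm h_j(x)\,c_j$.

The affine subspace $E'=h^{-1}(1,\dots,1)\subset E_r$ is $G$-invariant of dimension $r$. It meets $L$ in an orbit $\Lambda'$ of $A$. Its normal space in $E_r$ is the reduced permutation representation $W=\{x\in\bR^r\mid\sum x_j=0\}$. The Thom class of a vector bundle restricts on a subbundle to the Thom class of the subbundle times the Euler class of the quotient. Restricting $U$ to $E'$ therefore gives
$$
z_r|_G=\pm\,e(W)\cup z(E',\Lambda'),
$$
where both factors have coefficients twisted by the sign character.

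The subgroup $\bZ^r$ acts on $E'$ as the lattice of translations $A$. So $z(E',\Lambda')$ restricts to a generator on the fibre of the torus bundle $BG\to BB_r$. Integration along this fibre takes $z_r|_G$ to $\pm e(W)\in H^{r-1}(B_r;\bZ^{\mathrm{sgn}})$. When $r$ is a power of $p$, this Euler class is non-zero modulo $p$, by Vassiliev [V]; see also [BZ].
\end{proof}

\begin{proof}[Proof of Theorem \ref{braid}]
Let $y$ generate $H_{2r-1}(B_{2r};\bF_p)$, and put $z=z_r-r^nz_1$. As $p$ divides $r$, Lemma \ref{cable} shows that $z$ is non-zero on $\phi_*y$. This gives the first injection. By Lemma \ref{torsion} the class $z$ vanishes on every integral homology class. So $\phi_*y$ is not the reduction of an integral class, and its integral Bockstein is non-zero. That Bockstein is the image of a generator of $H_{2g}(B_{2g+2})$.
\end{proof}

\begin{thebibliography}{GKRW}
\small
\bibitem[BCG]{BCG} N. Bergeron, P. Charollois, L. E. Garc\'ia, {\it Transgressions of the Euler class and Eisenstein cohomology of $GL_N(\bZ)$}, Jpn. J. Math. 15 (2020).
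\bibitem[BZ]{BZ} P. Blagojevi\'c, G. Ziegler, {\it Convex equipartitions via equivariant obstruction theory}, Israel J. Math. 200 (2014).
\bibitem[BBK]{BBK} C.-F. B\"odigheimer, F. Boes, F. Kranhold, {\it Computations in the unstable homology of moduli spaces of Riemann surfaces}, arXiv:2209.08148.
\bibitem[BT]{BT} C.-F. B\"odigheimer, U. Tillmann, {\it Embeddings of braid groups into mapping class groups and their homology}, arXiv:1204.4310.
\bibitem[Bo]{Bo} S. Boldsen, {\it Improved homological stability for the mapping class group with integral or twisted coefficients}, Math. Z. 270 (2012).
\bibitem[CLM]{CLM} F. Cohen, T. Lada, J. P. May, {\it The homology of iterated loop spaces}, Lecture Notes in Math. 533, 1976.
\bibitem[E]{E} J. Ebert, {\it The low-dimensional homotopy of the stable mapping class group}, arXiv:0707.1014.
\bibitem[GKRW]{GKRW} S. Galatius, A. Kupers, O. Randal-Williams, {\it $E_2$-cells and mapping class groups}, Publ. Math. IH\'ES 130 (2019).
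\bibitem[GMT]{GMT} S. Galatius, I. Madsen, U. Tillmann, {\it Divisibility of the stable Miller--Morita--Mumford classes}, J. Amer. Math. Soc. 19 (2006).
\bibitem[H]{H} J. Harer, {\it Stability of the homology of the mapping class groups of orientable surfaces}, Ann. of Math. 121 (1985).
\bibitem[HVW]{HVW} O. Harr, M. Vistrup, N. Wahl, {\it Disordered arcs and Harer stability}, arXiv:2211.03858.
\bibitem[Io]{Io} E. Ionel, {\it Relations in the tautological ring of $\mathcal M_g$}, Duke Math. J. 129 (2005).
\bibitem[Iv]{Iv} N. Ivanov, {\it Stabilization of the homology of Teichm\"uller modular groups}, Algebra i Analiz 1 (1989).
\bibitem[La]{La} A. Lahtinen, {\it Higher operations in string topology of classifying spaces}, Math. Ann. 366 (2016).
\bibitem[Lu]{Lu} J. Lurie, {\it Higher algebra}, 2017.
\bibitem[MW]{MW} I. Madsen, M. Weiss, {\it The stable moduli space of Riemann surfaces: Mumford's conjecture}, Ann. of Math. 165 (2007).
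\bibitem[Mo]{Mo} S. Morita, {\it Generators for the tautological algebra of the moduli space of curves}, Topology 42 (2003).
\bibitem[Mu]{Mu} D. Mumford, {\it Towards an enumerative geometry of the moduli space of curves}, in Arithmetic and Geometry II, 1983.
\bibitem[PP]{PP} R. Pandharipande, A. Pixton, {\it Relations in the tautological ring of the moduli space of curves}, arXiv:1301.4561.
\bibitem[RW1]{RW1} O. Randal-Williams, {\it Resolutions of moduli spaces and homological stability}, J. Eur. Math. Soc. 18 (2016).
\bibitem[RW2]{RW2} O. Randal-Williams, {\it A chromatic approach to homological stability}, arXiv:2508.20629.
\bibitem[Sa]{Sa} T. Sakasai, {\it Lagrangian mapping class groups from a group homological point of view}, arXiv:0910.5262.
\bibitem[SeT]{SeT} G. Segal, U. Tillmann, {\it Mapping configuration spaces to moduli spaces}, Adv. Stud. Pure Math. 52 (2008).
\bibitem[SoT]{SoT} Y. Song, U. Tillmann, {\it Braids, mapping class groups, and categorical delooping}, Math. Ann. 339 (2007).
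\bibitem[Su]{Su} D. Sullivan, {\it La classe d'Euler r\'eelle d'un fibr\'e vectoriel \`a groupe structural $SL_n(\bZ)$ est nulle}, C. R. Acad. Sci. Paris 281 (1975).
\bibitem[V]{V} V. Vassiliev, {\it Braid group cohomologies and algorithm complexity}, Funct. Anal. Appl. 22 (1988).
\bibitem[W]{W} N. Wahl, {\it Homological stability for mapping class groups of surfaces}, in Handbook of Moduli III, 2013.
\end{thebibliography}

\end{document}
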